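\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\link}{link}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Examples}[Theorem]{Examples}

\begin{document}

\title[On the diameter of monomial ideals]{On the diameter of monomial ideals with relations of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a monomial ideal generated in degree $d$ whose relations are generated in degrees at most $d+s$, and join two generators if their least common multiple has degree at most $d+s$. We show that the largest diameter of this graph, over all such ideals with $d\leq rs$, is $r^{\Theta(\log r)}$. Thus the quasi-polynomial bound of Kalai and Kleitman has a scale-invariant form, and in this form it is sharp. For $s=1$ we obtain linearly presented squarefree ideals in $n$ variables of diameter $n^{\Omega(\sqrt{\log\log n})}$.
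\end{abstract}

\subjclass[2020]{Primary 13D02, 52B05; Secondary 05E40, 05E45.}
\keywords{monomial ideals, linear presentation, diameter, Kalai--Kleitman bound}

\maketitle

\section*{Introduction}

The relations of a monomial ideal can be read off from a graph. Let $I$ be a monomial ideal generated in degree $d$, and let $G_I$ be the graph on its minimal monomial generators in which $u$ and $v$ are adjacent if $\deg\lcm(u,v)=d+1$. From the lcm-lattice formula of \cite{GPW}, Bigdeli, Herzog and Zaare-Nahandi \cite[Corollary 1.2]{BHZ} deduced that $I$ is linearly presented exactly when any two generators $u,v$ are joined in $G_I$ by a path of divisors of $\lcm(u,v)$. They used the existence of these paths to study powers of edge ideals. Here we ask how long the paths have to be.

This question is the combinatorial core of the Hirsch problem on the diameter of polytopes. If $I$ is generated by the complements of the facets of a pure simplicial complex, then $G_I$ is the dual graph of the complex. The criterion then says that the complex is \emph{normal}: the facets containing any given face induce a connected subgraph. The argument of Kalai and Kleitman \cite{KK} needs nothing else and gives $\diam G_I\leq d^{O(\log d)}$, see \cite{EHRR} and \cite[Theorem 3.12]{S}. Refinements can be found in \cite{BM}, \cite{H}, \cite{LGY}, \cite{T}. Kalai conjectured a polynomial bound in this generality. His conjecture was the subject of the Polymath~3 project \cite[Section 3]{S}, and it is stated for ideals in \cite[Appendix A]{BO}.

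The search for matching lower bounds in abstract settings was taken up by Eisenbrand, H\"ahnle, Razborov and Rothvo\ss\ \cite{EHRR}, who found connected layer families of length $\Omega(n^2/\log n)$ on $n$ points. For normal complexes with $n$ vertices, Benedetti and Menara \cite{BM} record no diameter above $1.05n$. Very recently OpenAI announced polytopes whose diameter grows faster than every fixed power of the number of facets. We know this work only from the report in \cite{CW}, which states no rate of growth. We do not use it and cannot compare the methods, and we do not claim the mere failure of Kalai's conjecture as new. What remains is the order of growth, and first of all whether the Kalai--Kleitman bound is attained in any class of set systems to which its method applies. As far as we know, this has been achieved only for a relaxation from Polymath~3 which keeps the vertex sets of the layers and has no underlying complex, see \cite[Section 3]{S}.

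We answer this question by letting the degree of the relations vary. Call $I$ \emph{$s$-related} if $\beta_{1,j}(I)=0$ for $j>d+s$, and let $G_{I,s}$ be the graph in which distinct generators $u,v$ are adjacent if $\deg\lcm(u,v)\leq d+s$. For a real number $r\geq 1$ we set
\[
f(r)=\sup\{\diam G_{I,s} : \text{$I$ is $s$-related and generated in a degree $d\leq rs$}\},
\]
where $s\geq 1$ and the number of variables are arbitrary. All logarithms are to base $2$. Our main result (Theorem~\ref{sharp}) is that
\[
r^{(\log r)/200}\leq f(r)\leq r^{5\log r}\qquad\text{for all large $r$.}
\]
The upper bound is an adaptation of the method of Kalai and Kleitman. The lower bound is attained by squarefree ideals which are even linearly presented. Consequently, no argument which depends only on the ratio $d/s$ can improve the order of the exponent in their bound.

In Section~1 we extend the criterion of \cite{BHZ} to $s$-related ideals and use it to pass from an ideal to a sequence of simplicial complexes, which we call a layering. Section~2 goes in the opposite direction, with only a polynomial loss. Section~3 contains the proof of the main result. Its central step, Proposition~\ref{step}, multiplies the length of a sparse layering by a large factor, at a constant cost and without using up the sparsity.

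The examples of Section~3 need very many variables. In Section~4 we spread this cost over many repetitions. For all large $n$ we obtain a linearly presented squarefree ideal in $n$ variables with
\[
\diam G_I\geq n^{\sqrt{\log\log n}/250},
\]
whose resolution is in fact linear for at least $n^{1/3}$ steps (Theorem~\ref{linear}). We know of no earlier explicit superquadratic bound for this problem. The exact order of growth for $s=1$ is not determined here, and we do not claim that our examples come from polytopes.

\section{Monomial ideals with relations of small degree}

Throughout, $S$ is a polynomial ring over an arbitrary field $K$, and $I\subset S$ is a monomial ideal generated in degree $d$, with minimal monomial generating set $G(I)$. Following \cite{BHZ}, we write $\ind(I)>q$ if $\beta_{i,j}(I)=0$ whenever $i\leq q$ and $j>d+i$. For $u,v\in G(I)$ we denote by $G_{I,s}^{(u,v)}$ the subgraph of $G_{I,s}$ induced on the generators dividing $\lcm(u,v)$. Note that $G_{I,1}=G_I$. The case $s=1$ of the next statement is \cite[Corollary 1.2]{BHZ}.

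\begin{Proposition}
\label{criterion}
The ideal $I$ is $s$-related if and only if any two $u,v\in G(I)$ are joined by a path in $G_{I,s}^{(u,v)}$.
\end{Proposition}

\begin{proof}
Let $Z$ be the kernel of $\bigoplus_{u\in G(I)}Se_u\to I$, and let $Z'$ be its submodule generated by the elements of degree at most $d+s$. For a monomial $w$, the multigraded component $Z_w$ consists of the sums $\sum_{u\mid w}c_u(w/u)e_u$ with $c_u\in K$ and $\sum c_u=0$. It is spanned by the elements
\[
z_w(u,v)=(w/u)e_u-(w/v)e_v,\qquad u\mid w,\quad v\mid w.
\]
Each of them is a monomial multiple of $z_{\lcm(u,v)}(u,v)$. Hence $Z'_w$ is spanned by those $z_w(u,v)$ for which $\{u,v\}$ is an edge of $G_{I,s}$. So $z_w(u,v)$ lies in $Z'$ if and only if $u$ and $v$ are joined by a path of divisors of $w$. The assertion follows, because $Z=Z'$ if and only if all $z_{\lcm(u,v)}(u,v)$ lie in $Z'$.
\end{proof}

A simplicial complex on a finite set $V$ will mean a family of subsets of $V$ which contains $\emptyset$ and is closed under taking subsets. Not every point has to be a vertex. A \emph{layering} of \emph{length} $T\geq 2$ on $V$ is a sequence $\Delta=(\Delta_1,\ldots,\Delta_T)$ of simplicial complexes on $V$ such that for each $F\subset V$ the set $\{t: F\in\Delta_t\}$ is an interval, possibly empty. This is the connectivity condition of \cite{EHRR}. If we write $\Delta_{\leq a}=\bigcup_{t\leq a}\Delta_t$ and $\Delta_{\geq b}=\bigcup_{t\geq b}\Delta_t$, it says that
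\begin{equation}
\label{convex}
\Delta_{\leq a}\cap\Delta_{\geq b}\subset\Delta_t\qquad\text{for $a\leq t\leq b$.}
\end{equation}

A set is \emph{shared} if it belongs to $\Delta_t$ for at least two values of $t$. In particular $\emptyset$ is shared. We say that $\Delta$ has \emph{room} $g>0$ if for each $t$ and each shared $P\in\Delta_t$ there is $F\in\Delta_t$ with $P\subset F$ and $|F\setminus P|\geq g$. It has \emph{relative room} $\rho$ if it has room $\rho|V|$. Finally, $\Delta$ is \emph{$\delta$-sparse} if every face of every $\Delta_t$ has at most $\delta|V|$ elements.

\begin{Examples}\rm
\label{basic}
(a) A sequence of $T\geq 2$ pairwise disjoint simplices with $g$ vertices each is a layering on $Tg$ points. It is $1/T$-sparse and has room $g$, since only $\emptyset$ is shared.

(b) An initial segment of length at least $2$ of a layering with room $g$ is again a layering with room $g$.
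\end{Examples}

As in \cite{EHRR}, one obtains layerings by sorting generators by distance.

\begin{Corollary}
\label{tolayering}
Let $I$ be $s$-related, and suppose that $u,v\in G(I)$ have distance $\ell\geq 2$ in $G_{I,s}^{(u,v)}$. Then there is a layering of length $\lfloor \ell/2\rfloor+1$ with room $s$ on at most $2d$ points.
\end{Corollary}

\begin{proof}
Let $V=\{(i,a):1\leq a\leq\deg_{x_i}\lcm(u,v)\}$, so that $|V|\leq 2d$. To a vertex $w$ of $G_{I,s}^{(u,v)}$ we attach the set $F(w)=\{(i,a)\in V:a>\deg_{x_i}w\}$. For $1\leq t\leq\lfloor \ell/2\rfloor+1$ let $\Delta_t$ be generated by the sets $F(w)$ for which $w$ has distance $2(t-1)$ from $u$ in $G_{I,s}^{(u,v)}$.

Let $P\in\Delta_t\cap\Delta_{t'}$ with $t\neq t'$, say $P\subset F(w)\cap F(w')$ with $w$ and $w'$ at the corresponding distances from $u$. By Proposition~\ref{criterion}, $w$ and $w'$ are joined by a path of divisors of $\lcm(w,w')$. This path lies in $G_{I,s}^{(u,v)}$ and meets all intermediate distances, and $P\subset F(w'')$ for each of its vertices $w''$. Thus $\Delta$ is a layering. Moreover, $w$ and $w'$ are distinct and not adjacent, and so
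\[
|F(w)\setminus P|\geq |F(w)\setminus F(w')|=\deg\lcm(w,w')-d>s. \qedhere
\]
\end{proof}

\section{The ideal of a layering}

The faces of a layering may have very different sizes, and faces of consecutive complexes need not be close to each other. Nevertheless, Corollary~\ref{tolayering} has the following converse.

\begin{Theorem}
\label{toideal}
Suppose that there is a layering of length $T$ on $N$ points with relative room $\rho$. Let $q\geq 1$ be an integer, and put
\[
p=\lceil 8/\rho\rceil,\qquad n=(2q+1)Np^3\lceil\log T\rceil,\qquad s=4Np\lceil\log T\rceil.
\]
Then there is a squarefree monomial ideal $I$ in $n$ variables, generated in a single degree, such that
\begin{itemize}
\item[(a)] $I$ is linearly presented;
\item[(b)] $\diam G_I\geq\diam G_{I,s}\geq T-2$;
\item[(c)] $\ind(I)>q$.
\end{itemize}
\end{Theorem}

We begin with a construction which will be used again in Section~4. Let $\Delta$ be a layering of length $T$ on $V$ with room $g$. Let $b\geq 1$ and $h\geq 0$ be integers, and let $U_1,\ldots,U_T$ be subsets of a finite set $Q$ with
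\begin{equation}
\label{code}
|U_t|>h\quad\text{and}\quad |U_t\cap U_{t'}|\leq h\qquad\text{for all $t\neq t'$.}
\end{equation}
For $F\subset V\times[b]\times Q$ we write $F_{v,i}\subset Q$ for the fiber of $F$ over $(v,i)$. A \emph{$t$-frame} of $F$ is a pair $(P,Y)$ of disjoint subsets of $V$ such that $P$ is shared, $P\cup Y\in\Delta_t$, $|Y|\geq g$, and for all $i$
\[
|F_{v,i}|\leq h\ \text{ if } v\in P,\qquad F_{v,i}\subset U_t\ \text{ if } v\in Y,\qquad F_{v,i}=\emptyset\ \text{ otherwise.}
\]
Let $\Delta^*_t$ be the family of all $F$ which have a $t$-frame.

\begin{Lemma}
\label{mark}
The sequence $\Delta^*$ is a layering, and all fibers of a shared face of $\Delta^*$ have at most $h$ elements.
\end{Lemma}

\begin{proof}
A $t$-frame of $F$ is a $t$-frame of each subset of $F$, and $\emptyset$ has a $t$-frame because $\Delta$ has room $g$. So $\Delta_t^*$ is a simplicial complex.

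Let $F\in\Delta^*_t\cap\Delta^*_{t'}$ with $t<t'$. A fiber with more than $h$ elements would lie in $U_t\cap U_{t'}$, contrary to (\ref{code}). The projection $P$ of $F$ to $V$ lies in $\Delta_t\cap\Delta_{t'}$, and hence is a shared face of $\Delta_j$ for $t\leq j\leq t'$. Since $\Delta$ has room $g$, there is a set $Y$ for which $(P,Y)$ is a $j$-frame of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{toideal}]
Let $a=p^2\lceil\log T\rceil$, $h=2a/p$ and $Q=[a]\times[p]$. Let $U_1,\ldots,U_T$ be the graphs of independent uniformly random maps $[a]\to[p]$. For $t\neq t'$ the number $|U_t\cap U_{t'}|$ is binomially distributed with mean $a/p$. By Hoeffding's inequality it exceeds $h$ with probability at most $e^{-2a/p^2}\leq T^{-2}$. Hence some choice satisfies (\ref{code}).

We apply Lemma~\ref{mark} with $b=1$ and $g=\rho N$, and obtain a layering $\Delta^*$ on a set $V^*$ with $Nap$ elements. Note that $s=2Nh$. A shared face has at most $Nh$ elements. A facet of $\Delta_t^*$ with $t$-frame $(P,Y)$ contains $Y\times\{1\}\times U_t$, and so has at least $\rho Na\geq 4Nh$ elements. Therefore
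\begin{equation}
\label{gap}
\text{shared faces have size $<s$, and facets of any $\Delta_t^*$ have size $\geq 2s$.}
\end{equation}

Let $W=[2q+1]\times V^*$, so that $|W|=n$. We view a subset of $W$ as a list of $2q+1$ subsets of $V^*$, called its \emph{rows}. Let $\Theta_t$ be the complex of all sets whose rows lie in $\Delta_t^*$. For $t<T$ let $\Sigma_t$ be the complex of all sets whose rows lie in $\Delta_t^*\cup\Delta_{t+1}^*$. We put
\[
\Sigma=\Sigma_1\cup\cdots\cup\Sigma_{T-1},\qquad D=2(q+1)s.
\]
By (\ref{gap}), all facets of $\Theta_t$, $\Sigma_t$ and $\Sigma$ have more than $D$ elements. Let $I\subset K[x_w:w\in W]$ be generated by the monomials $u_F=\prod_{w\notin F}x_w$ with $F\in\Sigma$ and $|F|=D$. They have degree $d=n-D$.

\medskip
(a) We apply Proposition~\ref{criterion}. Let $u=u_F$ and $v=u_{F'}$ be distinct generators, and let $P=F\cap F'$. The vertices of $G_{I,1}^{(u,v)}$ correspond to the faces of $\Sigma$ of size $D$ containing $P$.

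Call $B\subset W$ a \emph{$t$-block} if $P\subset B$ and each row of $B$ is a facet of $\Delta_t^*$ or of $\Delta_{t+1}^*$. The sets of size $D$ between $P$ and a given block induce a connected subgraph. Two $t$-blocks which differ in one row have at least $4qs\geq D$ common elements, and so their subgraphs meet. By changing one row at a time we see that all $t$-blocks belong to one component.

Now let $F\in\Sigma_t$ and $F'\in\Sigma_{t'}$, say with $t\leq t'$. Then $F$ lies in a $t$-block and $F'$ in a $t'$-block. For $t<j\leq t'$ we have $P\in\Theta_j$ by (\ref{convex}), and a facet of $\Theta_j$ containing $P$ is both a $(j-1)$-block and a $j$-block. Hence $u$ and $v$ lie in the same component.

\medskip
(b) The first inequality holds because $G_I$ is a spanning subgraph of $G_{I,s}$. Let $u_F$ and $u_{F'}$ be adjacent in $G_{I,s}$, with $F\in\Sigma_t$ and $F'\in\Sigma_{t'}$. Then $|F\cap F'|\geq D-s=(2q+1)s$, and by (\ref{gap}) some row of $F\cap F'$ is not shared. The only $j$ for which this row lies in $\Delta_j^*$ belongs to $\{t,t+1\}\cap\{t',t'+1\}$. Thus $|t-t'|\leq 1$.

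Choose faces of size $D$ in $\Theta_1\subset\Sigma_1$ and in $\Theta_T\subset\Sigma_{T-1}$. They are distinct by (\ref{gap}), and the corresponding generators have distance at least $T-2$.

\medskip
(c) The Betti numbers of $I$ occur in multidegrees $W\setminus P$ with $P\in\Sigma$. By Hochster's formula in the form \cite[Theorem 1.34]{MS}, $\beta_{i,W\setminus P}(I)$ is the dimension of $\widetilde H_{i-1}(\Lambda;K)$, where $\Lambda$ consists of the faces of $\link_\Sigma P$ of size at most $D-|P|$. Suppose that $n-|P|>d+i$, that is, $i+1\leq D-|P|$. Then $\widetilde H_{i-1}(\Lambda;K)=\widetilde H_{i-1}(\link_\Sigma P;K)$. So it suffices to show that
\begin{equation}
\label{vanish}
\widetilde H_j(\link_\Sigma P;K)=0\qquad\text{for $j<q$ and $|P|<D$.}
\end{equation}

At least $q+1$ rows of such a set $P$ have fewer than $2s$ elements. By (\ref{gap}), the link of $P$ in $\Sigma_t$ or in $\Theta_t$ is therefore either void, or a join in which at least $q+1$ factors have a vertex. In both cases its reduced homology vanishes in degrees $j<q$. By (\ref{convex}) we have
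\[
(\Sigma_1\cup\cdots\cup\Sigma_{t-1})\cap\Sigma_t=\Theta_t\qquad\text{for $1<t<T$.}
\]
Since links commute with unions and intersections, (\ref{vanish}) follows from the Mayer--Vietoris sequence by induction on $t$.
\end{proof}

\section{The maximal diameter of $s$-related ideals}

We can now determine the order of $\log f(r)$.

\begin{Theorem}
\label{sharp}
Let $r\geq 1$ be a real number.
\begin{itemize}
\item[(a)] If $I$ is $s$-related and generated in degree $d\leq rs$, then
\[
\diam G_{I,s}\leq 2^{(2\log r+5)^2}.
\]
\item[(b)] If $r$ is sufficiently large, then there exist $s\geq 1$ and a linearly presented squarefree monomial ideal $I$, generated in a degree $d\leq rs$, with
\[
\diam G_{I,s}\geq r^{(\log r)/200}.
\]
\end{itemize}
\end{Theorem}

Both parts will be deduced from statements on layerings. Kalai and Kleitman look for a vertex common to the two ends of a sequence of layers. For (a) we need a large common face instead, and so we keep track of how many faces are used to cover a set of vertices.

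\begin{Proposition}
\label{upper}
Let $i\geq 0$ be an integer and $\ell_i=2\cdot 3^i\cdot 2^{i^2}$. If a layering $\Delta$ on $V$ has room $g$ and length at least $\ell_i$, then $|V|\geq(3/2)^ig$.
\end{Proposition}

\begin{proof}
We prove the following by induction on $i$, and then take $P=\emptyset$. Let $J$ be an interval of $\ell_i$ indices, and let $P\in\Delta_t$ for all $t\in J$. Then there are at most $2^i$ faces of $\bigcup_{t\in J}\Delta_t$, each containing $P$, which together cover at least $(3/2)^ig$ points outside $P$.

For $i=0$ this is the definition of room. Assume the claim for $i$, and put $m=2^i$ and $\gamma=(3/2)^ig$. An interval $J$ of $\ell_{i+1}=6m^2\ell_i$ indices splits into consecutive intervals $J_1,\ldots,J_{6m^2}$ of $\ell_i$ indices each. Set $P_0=P$.

Let $1\leq k\leq 3m^2$, and suppose that $P_{k-1}\supset P$ lies in $\Delta_t$ for all $t\in J_k\cup\cdots\cup J_{6m^2+1-k}$. We apply the induction hypothesis to $P_{k-1}$ on $J_k$ and on $J_{6m^2+1-k}$. This gives two families of at most $m$ faces. Let $Y$ and $Y'$ be the sets of points outside $P_{k-1}$ which they cover. If $|Y\cup Y'|\geq 3\gamma/2$, then the two families together prove the claim. Otherwise $|Y\cap Y'|>\gamma/2$, and there are faces $F$ and $F'$, one from each family, with
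\[
|(F\cap F')\setminus P_{k-1}|\geq\gamma/(2m^2).
\]
We set $P_k=F\cap F'$. By (\ref{convex}) it lies in $\Delta_t$ for all $t$ between $J_k$ and $J_{6m^2+1-k}$.

If the second case occurs for all $k$, then the single face $P_{3m^2}$ has at least $3\gamma/2$ points outside $P$, and the claim holds as well.
\end{proof}

We turn to the construction. Let $\Delta$ be a $\delta$-sparse layering of length $T$ on a set $\Omega$ with relative room $\rho$, and let $m$ be a positive integer with $m\delta\leq 1/4$. We want to run through $\Delta$ once in each coordinate of $\Omega^m$. The faces which the $j$-th run has in common with earlier runs must then survive throughout the $j$-th run. We control them by two notions of smallness, of which one becomes weaker and the other stronger as $j$ grows.

The \emph{density} of $A\subset\Omega^j$ is $|A|/|\Omega|^j$, where $\Omega^0$ is a single point. Let $\pi_j\colon\Omega^m\to\Omega^j$ be the projection to the first $j$ coordinates. We consider the simplicial complexes
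\begin{align*}
\mathcal L_j&=\{F\subset\Omega^m:\text{$\pi_j(F)$ has density at most $j\delta$}\},\\
\mathcal D_j&=\{F\subset\Omega^m:\text{$|F\cap\pi_{j-1}^{-1}(y)|\leq\delta\,|\pi_{j-1}^{-1}(y)|$ for all $y\in\Omega^{j-1}$}\},
\end{align*}
defined for $0\leq j\leq m$ and $1\leq j\leq m$, respectively. For $1\leq j\leq m$ we set
\[
X_j=\mathcal L_{j-1}\cap\mathcal D_j,\qquad Z_j=\mathcal L_j\cap\mathcal D_j.
\]
For $F\subset\Omega^m$ and $y\in\Omega^{j-1}$ let $F[y]=\{\omega\in\Omega:(y,\omega)\in\pi_j(F)\}$. Finally, for $t\in[T]$ let $C_{j,t}$ be the simplicial complex of all $F\in\mathcal D_j$ for which each of the two sets
\begin{equation}
\label{bad}
\{y\in\Omega^{j-1}:F[y]\notin\Delta_{\leq t}\},\qquad \{y\in\Omega^{j-1}:F[y]\notin\Delta_{\geq t}\}
\end{equation}
has density at most $(j-1)\delta$.

\begin{Lemma}
\label{register}
With this notation the following holds.
\begin{itemize}
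\item[(a)] $X_j\subset C_{j,t}\subset Z_j$, and each face of $Z_j$ has density at most $\delta$.
\item[(b)] $Z_i\cap Z_l\subset Z_j$ for $i\leq j\leq l$, and $Z_i\cap Z_l\subset X_j$ for $i<j\leq l$.
\item[(c)] $C_j=(C_{j,1},\ldots,C_{j,T})$ is a layering with relative room $\rho/2$.
\end{itemize}
\end{Lemma}

\begin{proof}
The density of $\pi_{j+1}(F)$ is at most that of $\pi_j(F)$, and so $\mathcal L_j\subset\mathcal L_{j+1}$. Each fiber of $\pi_{j-1}$ is a disjoint union of fibers of $\pi_j$, and so $\mathcal D_{j+1}\subset\mathcal D_j$. Since $Z_i\cap Z_l\subset\mathcal L_i\cap\mathcal D_l$, this proves (b).

\medskip
(a) If $y\notin\pi_{j-1}(F)$, then $F[y]=\emptyset$. Hence both sets in (\ref{bad}) lie in $\pi_{j-1}(F)$, which gives $X_j\subset C_{j,t}$. Now let $F\in C_{j,t}$. For all $y$ outside the first set in (\ref{bad}), the set $F[y]$ has density at most $\delta$, because $\Delta$ is $\delta$-sparse. Thus $\pi_j(F)$ has density at most $(j-1)\delta+\delta$, and $F\in Z_j$. The last assertion holds because $Z_j\subset\mathcal D_1$.

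\medskip
(c) As $t$ increases, the first set in (\ref{bad}) shrinks and the second one grows. Therefore $C_j$ is a layering.

Let $F\in C_{j,t}\cap C_{j,t'}$ with $t\neq t'$, and write $\{t,t'\}=\{a,b\}$ with $a<b$. The set
\[
A=\{y\in\Omega^{j-1}:F[y]\in\Delta_{\leq a}\cap\Delta_{\geq b}\}
\]
has density at least $1-2(j-1)\delta\geq 1/2$. For $y\in A$ the set $F[y]$ is a shared face of $\Delta_t$, by (\ref{convex}). Choose $E_y\in\Delta_t$ with $F[y]\subset E_y$ and $|E_y\setminus F[y]|\geq\rho|\Omega|$, and put
\[
F'=F\cup\bigcup_{y\in A}\pi_j^{-1}(\{y\}\times E_y).
\]
Over a point $y\notin A$ nothing has changed. Over a point $y\in A$ the set $F'$ is exactly $\pi_j^{-1}(\{y\}\times E_y)$. It fills at most the fraction $\delta$ of the fiber, and $F'[y]=E_y\in\Delta_t$. Hence $F'\in C_{j,t}$, and $F'\setminus F$ has density at least $\rho/2$.
\end{proof}

Lemma~\ref{register}(b) protects the $j$-th run against earlier runs only. To handle the later ones as well we take six copies of $\Omega^m$. Three of them go through the coordinates in increasing order, and three in decreasing order. The following sets decide which copy records the time within a run:
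\[
\begin{array}{lll}
P_1=\{4,5,6\},&P_2=\{1,4,5\},&P_3=\{1,4,6\},\\
P_4=\{1,2,3\},&P_5=\{1,3,4\},&P_6=\{1,2,4\}.
\end{array}
\]
We have $p\notin P_p$, and the sets $R_p=P_p\cup\{p\}$ are the six $4$-subsets of $[6]$ containing $\{1,4\}$. The $3$-subsets containing $\{1,4\}$ are $P_2,P_3,P_5,P_6$. Consequently,
\begin{equation}
\label{six}
\text{if $p\neq p'$, then $R_p\cap R_{p'}$ is contained in one of $P_1,\ldots,P_6$.}
\end{equation}

\begin{Proposition}
\label{step}
Let $\Delta$ be a $\delta$-sparse layering of length $T$ on $\Omega$ with relative room $\rho$, and let $m$ be a positive integer with $m\delta\leq 1/4$. Then there is a $\delta$-sparse layering of length $mT$ on $[6]\times\Omega^m$ with relative room $\rho/12$.
\end{Proposition}

\begin{proof}
We write a subset of $[6]\times\Omega^m$ as $F=(F_1,\ldots,F_6)$. For $j\in[m]$ and $c\in[6]$ let $j(c)=j$ if $c\leq 3$, and $j(c)=m+1-j$ if $c\geq 4$. Call $F$ \emph{$j$-admissible} if $F_c\in Z_{j(c)}$ for all $c$, and put
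\[
\sigma_j(F)=\{c\in[6]:F_c\notin X_{j(c)}\}.
\]
Let $\Gamma_{j,t}$ consist of all $j$-admissible $F$ such that
\[
\sigma_j(F)\subset R_p\quad\text{and}\quad F_p\in C_{j(p),t}\qquad\text{for some $p\in[6]$.}
\]
These are simplicial complexes, and we order them lexicographically by $(j,t)$. By Lemma~\ref{register}(a), each face has at most $6\delta|\Omega|^m$ elements.

Call a $j$-admissible set $F$ \emph{$j$-free} if $\sigma_j(F)\subset P_p$ for some $p$. We make three observations.
\begin{itemize}
\item[(i)] If $F$ is $j$-free, then $F\in\Gamma_{j,t}$ for all $t$. Indeed, if $\sigma_j(F)\subset P_p$, then $F_p\in X_{j(p)}\subset C_{j(p),t}$.
\item[(ii)] Suppose that $F$ lies in some $\Gamma_{j,t_0}$ and is not $j$-free. By (\ref{six}) there is exactly one $p$ with $\sigma_j(F)\subset R_p$. Hence $F\in\Gamma_{j,t}$ if and only if $F_p\in C_{j(p),t}$.
\item[(iii)] If $F$ is $i$-admissible and $l$-admissible with $i<l$, then $F$ is $j$-free for $i\leq j\leq l$. Indeed, Lemma~\ref{register}(b) shows that $F$ is $j$-admissible. For $j>i$ it gives $F_c\in X_{j(c)}$ for $c\leq 3$, so that $\sigma_j(F)\subset P_1$. For $j<l$ and $c\geq 4$ we have $l(c)<j(c)\leq i(c)$, so that $F_c\in X_{j(c)}$ and $\sigma_j(F)\subset P_4$.
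\end{itemize}

If $F$ occurs in $\Gamma_{j,t}$ for more than one value of $j$, then the pairs $(j,t)$ at which it occurs form an interval by (iii) and (i). If it occurs for only one $j$, the same holds by (i), (ii) and Lemma~\ref{register}(c). So $\Gamma$ is a layering.

Let $F\in\Gamma_{j,t}$ be shared. We claim that there is $p$ such that $\sigma_j(F)\subset R_p$ and $F_p\in C_{j(p),t}$ is a shared face of the layering $C_{j(p)}$. If $F$ is $j$-free, this was seen in (i). Otherwise, by (iii), $F$ occurs only for this value of $j$, hence for two values of $t$, and the claim follows from (ii).

By Lemma~\ref{register}(c) we can enlarge $F_p$ inside $C_{j(p),t}$ by at least $\rho|\Omega|^m/2$ points. The enlarged set is still $j$-admissible, and $\sigma_j(F)$ gains at most the element $p\in R_p$. Hence the enlarged set belongs to $\Gamma_{j,t}$, and $\Gamma$ has relative room $\rho/12$.
\end{proof}

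Since $\delta$ is unchanged, this step can be repeated with the same $m$.

\begin{Corollary}
\label{gadget}
For each integer $k\geq 2$ there is a layering of length $2^{k^2}$ with relative room $2^{-7k}$ on a set of $N$ points, where $\log N\leq 2^{2k^2}$.
\end{Corollary}

\begin{proof}
Let $m=2^k$. We start with the layering of Example~\ref{basic}(a) consisting of $4m$ single points, for which $\delta=\rho=1/(4m)$, and apply Proposition~\ref{step} $k$ times. The result has length $4m^{k+1}\geq 2^{k^2}$ and relative room $2^{-k-2}12^{-k}\geq 2^{-7k}$. By Example~\ref{basic}(b) we may shorten it to length $2^{k^2}$. Each step replaces $M\geq 6$ points by $6M^m\leq M^{2m}$ points. Hence $\log N\leq(2m)^k(k+2)\leq 2^{2k^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
(a) Let $\ell\geq 2$ be the distance of two generators $u,v$ in $G_{I,s}^{(u,v)}$. Corollary~\ref{tolayering} gives a layering of length $T>\ell/2$ with room $s$ on at most $2rs$ points. For $i=\lceil 2\log(2r)\rceil$ we have $(3/2)^i>2r$. Therefore $T<\ell_i\leq 2^{(i+1)^2}$ by Proposition~\ref{upper}. Since $i+1\leq 2\log r+4$, we obtain $\ell<2T\leq 2^{(2\log r+5)^2}$.

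\medskip
(b) Let $k=\lfloor(\log r-6)/14\rfloor$. We apply Theorem~\ref{toideal} with $q=1$ to the layering of Corollary~\ref{gadget}. Here $p=2^{7k+3}$, and so
\[
d/s\leq n/s=3p^2/4\leq 2^{14k+6}\leq r.
\]
Moreover, $\diam G_{I,s}\geq 2^{k^2}-2$. As $k\geq(\log r-20)/14$, this is at least $r^{(\log r)/200}$ for large $r$.
\end{proof}

A linearly presented ideal is $s$-related for every $s$. So part (a) has the following consequence, which applies in particular to the boundary of a simplicial polytope.

\begin{Corollary}
Consider a normal simplicial complex with $n$ vertices and facets of size $D<n$, and let $0<\varepsilon\leq 1$. One can pass from any facet to any other in at most $2^{(2\log(1/\varepsilon)+5)^2}$ steps from facet to facet, each of which exchanges at most $\lceil\varepsilon(n-D)\rceil$ vertices.
\end{Corollary}

By part (b), the order of the exponent cannot be improved for normal complexes.

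\section{Linearly presented ideals of large diameter}

Finally we bound the diameter of $G_I$ from below in terms of the number of variables.

\begin{Theorem}
\label{linear}
For every sufficiently large $n$ there is a squarefree monomial ideal $I\subset K[x_1,\ldots,x_n]$, generated in a single degree, with
\[
\ind(I)>n^{1/3}\qquad\text{and}\qquad\diam G_I\geq n^{\sqrt{\log\log n}/250}.
\]
\end{Theorem}

The proof uses two ways of running one layering inside each layer of another. In both of them the pairs $(t,t')$ are ordered lexicographically. The first is a plain product.

\begin{Lemma}
\label{product}
Let $\Delta$ and $\Delta'$ be layerings on $V$ and $V'$, of lengths $T$ and $T'$, with relative room $\rho$ and $\rho'$. Then there is a layering of length $TT'$ on $V\times V'$ with relative room $\rho\rho'$.
\end{Lemma}

\begin{proof}
For $F\subset V\times V'$ and $\omega\in V'$ let $F_\omega\subset V$ be the fiber over $\omega$, and let $\lambda(F)$ be the set of all $\omega$ for which $F_\omega$ is not shared. We define the simplicial complexes
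\[
\Gamma_{t,t'}=\{F:\text{$F_\omega\in\Delta_t$ for all $\omega$, and $\lambda(F)\in\Delta'_{t'}$}\}.
\]
If $\lambda(F)=\emptyset$, then $F$ occurs for an interval of values $t$ and all $t'$. Otherwise it occurs for at most one $t$ and an interval of values $t'$. So $\Gamma$ is a layering, and $\lambda(F)$ is shared whenever $F$ is shared.

Given a shared $F\in\Gamma_{t,t'}$, choose $E\in\Delta'_{t'}$ containing $\lambda(F)$ and at least $\rho'|V'|$ further points. For each $\omega\in E\setminus\lambda(F)$ enlarge the shared face $F_\omega$ inside $\Delta_t$ by at least $\rho|V|$ points. The resulting set $F'$ satisfies $\lambda(F')\subset E$, and hence lies in $\Gamma_{t,t'}$.
\end{proof}

In the second construction the size of the outer layering no longer appears as a factor. It is only subtracted from the room.

\begin{Lemma}
\label{substitution}
Let $\Delta$ be a layering of length $2^a$ on $N$ points with relative room $\rho$, where $a$ is a positive integer. Let $\Delta'$ be a layering of length $T'$ on $M$ points with room $g'>N$. Then there is a layering of length $2^aT'$ with room $g'-N$ on at most $4a\rho^{-1}M\log(2M)$ points.
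\end{Lemma}

\begin{proof}
Let $V$ and $V'$ be the underlying sets. Note that $M\geq g'>N$. Put $b=\lceil M\log(2M)/(\rho N)\rceil$, so that $Nb\leq 2\rho^{-1}M\log(2M)$. There is a map $\varphi\colon V\times[b]\to V'$ such that
\begin{equation}
\label{disperser}
|V'\setminus\varphi(Y\times[b])|<N\qquad\text{for all $Y\subset V$ with $|Y|\geq\rho N$.}
\end{equation}
This is the usual random construction of a disperser, see \cite{Si}: a uniformly random map violates (\ref{disperser}) with probability at most
\[
2^NM^N(1-N/M)^{\rho Nb}\leq(2M)^Ne^{-N\log(2M)}<1.
\]

Let $Q=[a]\times\{0,1\}$, and let $U_1,\ldots,U_{2^a}$ be the graphs of all maps $[a]\to\{0,1\}$. They satisfy (\ref{code}) with $h=a-1$. Let $\Delta^*$ be the layering of Lemma~\ref{mark} for $g=\rho N$. Its underlying set $V\times[b]\times Q$ has $2aNb$ elements, which is within the required bound. We put
\[
\lambda(F)=\{\varphi(v,i):|F_{v,i}|>h\},\qquad \Gamma_{t,t'}=\{F\in\Delta_t^*:\lambda(F)\in\Delta'_{t'}\}.
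\]
If $\lambda(F)\neq\emptyset$, then $F$ lies in at most one $\Delta_t^*$, by Lemma~\ref{mark}. As in the proof of Lemma~\ref{product} it follows that $\Gamma$ is a layering, and that $\lambda(F)$ is shared whenever $F$ is a shared face of $\Gamma$.

Let $F\in\Gamma_{t,t'}$ be shared, and let $(P,Y)$ be a $t$-frame of $F$. Choose $E\in\Delta'_{t'}$ with $\lambda(F)\subset E$ and $|E\setminus\lambda(F)|\geq g'$. By (\ref{disperser}), at least $g'-N$ elements of $E\setminus\lambda(F)$ are of the form $\varphi(v,i)$ with $v\in Y$. For each of them we pick one such pair $(v,i)$. Since $\varphi(v,i)\notin\lambda(F)$, the fiber $F_{v,i}$ is a proper subset of $U_t$, and we replace it by $U_t$. The resulting set $F'$ has the $t$-frame $(P,Y)$ and satisfies $\lambda(F')\subset E$. Thus $F'\in\Gamma_{t,t'}$ and $|F'\setminus F|\geq g'-N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
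All estimates below hold for sufficiently large $n$. Put
\[
k=\left\lfloor\tfrac12\sqrt{\log\log n}\right\rfloor,\qquad L=\left\lfloor\frac{\log n}{100k^2}\right\rfloor.
\]
Then $2^{4k^2}\leq\log n\leq 2^{5k^2}$. We combine $k$ copies of the layering of Corollary~\ref{gadget} by Lemma~\ref{product}. This gives a layering $\Delta$ of length $2^{k^3}$ with relative room $2^{-7k^2}$ on $N$ points, where $\log N\leq k2^{2k^2}\leq k\sqrt{\log n}$.

We start with two disjoint simplices with $LN+1$ vertices each. They form a layering of length $2$ with room $LN+1$ on at most $n^{0.01}$ points. Now we apply Lemma~\ref{substitution} $L$ times, always with the same $\Delta$, and with the previous result as $\Delta'$. Before each application the room exceeds $N$. As long as the current number $M$ of points satisfies $2M\leq n$, one application multiplies it by at most
\[
4k^3\cdot 2^{7k^2}\cdot 2^{5k^2}\leq 2^{13k^2}.
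\]
By induction the number of points never exceeds $n^{0.01}2^{13k^2L}\leq n^{0.14}$. We end with a layering of length $T=2^{k^3L+1}$ with room $1$ on $M\leq n^{0.14}$ points.

To this layering we apply Theorem~\ref{toideal} with $\rho=1/M$ and $q=\lceil n^{1/3}\rceil$. The number of variables needed is
\[
(2q+1)M(8M)^3(k^3L+1)\leq n,
\]
and the remaining variables are left unused. The resulting ideal satisfies $\ind(I)>q$ and $\diam G_I\geq T-2\geq 2^{k^3L}$. Finally,
\[
k^3L\geq\frac{k\log n}{100}-k^3\geq\frac{\log n\,\sqrt{\log\log n}}{250}. \qedhere
\]
\end{proof}

Let $I$ be generated by the complements of the facets of a pure simplicial complex, and let $q\geq 1$. By \cite[Corollary 3.7]{Y}, the Stanley--Reisner ring of the complex satisfies Serre's condition $(S_{q+1})$ if and only if $\ind(I)>q$. Thus Theorem~\ref{linear} can be restated as follows.

\begin{Corollary}
For every sufficiently large $n$ there is a normal simplicial complex with at most $n$ vertices whose dual graph has diameter at least $n^{\sqrt{\log\log n}/250}$, and whose Stanley--Reisner ring satisfies $(S_q)$ for all $q\leq n^{1/3}$ over every field.
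\end{Corollary}

Sorting the facets by their distance from a suitable facet gives the same lower bound for the connected layer families of \cite{EHRR}.

\begin{thebibliography}{99}

\bibitem{BM}
B.~Benedetti and G.~Menara, \textit{Diameter bounds for complexes that are close to flag or close to normal}, arXiv:2611.08071 (2026).

\bibitem{BHZ}
M.~Bigdeli, J.~Herzog and R.~Zaare-Nahandi, \textit{On the index of powers of edge ideals}, Comm. Algebra \textbf{46} (2018), 1080--1095. We use the numbering of the arXiv version.

\bibitem{BO}
G.~Butbaia, P.~Orland, C.~Huang, D.~Passaro, L.~Fagan, M.~Tarquini, H.~Dao, D.~Eisenbud, A.~Shehper and S.~Gukov, \textit{Hierarchical reinforcement learning for sparse-reward search in commutative algebra}, arXiv:2606.22922 (2026).

\bibitem{CW}
Y.~Chen and A.~Wiebe, \textit{Non-realizability of 4091 topological prismatoids}, arXiv:2611.38348 (2026).

\bibitem{EHRR}
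F.~Eisenbrand, N.~H\"ahnle, A.~Razborov and T.~Rothvo\ss, \textit{Diameter of polyhedra: limits of abstraction}, Math. Oper. Res. \textbf{35} (2010), 786--794.

\bibitem{GPW}
V.~Gasharov, I.~Peeva and V.~Welker, \textit{The lcm-lattice in monomial resolutions}, Math. Res. Lett. \textbf{6} (1999), 521--532.

\bibitem{H}
B.~Holmes, \textit{On the diameter of dual graphs of Stanley--Reisner rings and Hirsch type bounds on abstractions of polytopes}, Electron. J. Combin. \textbf{25} (2018); arXiv:1611.07354.

\bibitem{KK}
G.~Kalai and D.~J.~Kleitman, \textit{A quasi-polynomial bound for the diameter of graphs of polyhedra}, Bull. Amer. Math. Soc. \textbf{26} (1992), 315--316.

\bibitem{LGY}
T.~Liu, D.~Ge and Y.~Ye, \textit{A curved-path refinement of the Kalai--Kleitman diameter bound}, arXiv:2609.33434 (2026).

\bibitem{MS}
E.~Miller and B.~Sturmfels, \textit{Combinatorial Commutative Algebra}, Graduate Texts in Mathematics 227, Springer, 2005.

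\bibitem{S}
F.~Santos, \textit{Recent progress on the combinatorial diameter of polytopes and simplicial complexes}, TOP \textbf{21} (2013), 426--460.

\bibitem{Si}
M.~Sipser, \textit{Expanders, randomness, or time versus space}, J. Comput. System Sci. \textbf{36} (1988), 379--383.

\bibitem{T}
M.~J.~Todd, \textit{An improved Kalai--Kleitman bound for the diameter of a polyhedron}, SIAM J. Discrete Math. \textbf{28} (2014), 1944--1947.

\bibitem{Y}
K.~Yanagawa, \textit{Alexander duality for Stanley--Reisner rings and squarefree $\mathbb N^n$-graded modules}, J. Algebra \textbf{225} (2000), 630--645.

\end{thebibliography}

\end{document}
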